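\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Rem}[subsubsection]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\cA}{\mathcal A}\nc{\cF}{\mathcal F}\nc{\cG}{\mathcal G}\nc{\cI}{\mathcal I}
\nc{\cL}{\mathcal L}\nc{\cO}{\mathcal O}\nc{\cR}{\mathcal R}\nc{\cU}{\mathcal U}
\nc{\bA}{\mathbb A}\nc{\ZZ}{\mathbb Z}\nc{\sS}{\mathsf S}\nc{\sW}{\mathsf W}
\nc{\dG}{\check G}\nc{\dP}{\check P}\nc{\dM}{\check M}\nc{\dB}{\check B}\nc{\dT}{\check T}
\nc{\dg}{\check{\mathfrak g}}\nc{\du}{\check{\mathfrak u}}\nc{\dt}{\check{\mathfrak t}}
\nc{\dm}{\check{\mathfrak m}}\nc{\gs}{\mathfrak s}\nc{\gt}{\mathfrak t}
\nc{\Gr}{\on{Gr}}\nc{\SI}{\on{SI}}\nc{\Sph}{\on{Sph}}\nc{\Sat}{\on{Sat}}
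\nc{\Rep}{\on{Rep}}\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\RHom}{\on{RHom}}
\nc{\RG}{\on{R\Gamma}}\nc{\Sym}{\on{Sym}}\nc{\IC}{\on{IC}}\nc{\CT}{\on{CT}}
\nc{\Av}{\on{Av}}\nc{\wt}{\on{wt}}\nc{\pr}{\on{pr}}\nc{\id}{\on{id}}
\nc{\coind}{\on{coind}}\nc{\Ind}{\on{Ind}}\nc{\IndCoh}{\on{IndCoh}}
\nc{\Spin}{\on{Spin}}\nc{\Bun}{\on{Bun}}\nc{\Bunb}{\overline{\on{Bun}}}
\nc{\colim}{\operatorname*{colim}}\nc{\si}{\frac{\infty}{2}}
\nc{\iso}{\,\widetilde\to\,}\nc{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}

\begin{document}
\title{Extensions of parabolic semi-infinite sheaves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $P$ be a parabolic subgroup of a connected reductive group $G$. We consider the parabolic semi-infinite category on the affine Grassmannian, with coefficients of any characteristic. Its heart is $\Rep(\dP)$, and we prove that the Ext algebra of the regular representation is $\Sym((\dg/\du(P))[-2])$. This determines the $!$-restrictions of the semi-infinite parabolic $\IC$-sheaves. On the way we show that the $\IC$-stalks of Drinfeld's compactification $\Bunb_B$ do not depend on the coefficient field, bad primes included. Finally, we prove that the spectral description of the category given by Dhillon and Lysenko is t-exact in characteristic zero, and that it has no analog for $\Spin(12)$ in characteristic two.
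\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\ssec{Context}

\sssec{} Let $G$ be a connected reductive group over an algebraically closed field $k$, and $P=M\cdot U(P)$ a parabolic subgroup. Put $\cO=k[[t]]$, $F=k((t))$. The parabolic semi-infinite category $\SI_P$ consists of the sheaves on $\Gr_G$ equivariant under $H=M(\cO)U(P)(F)$. It is the derived Satake category for $P=G$, and the category of Gaitsgory \cite{Ga} for $P=B$.

For a coefficient field $e$ of characteristic zero, Dhillon and Lysenko \cite{DL} put a t-structure on $\SI_P$ and constructed the semi-infinite $\IC$-sheaves $\IC^{\si}_{P,\eta}$ in its heart. Using \cite{CD, CR}, they obtained an equivalence
\begin{equation}\label{spectral}
\Xi:\SI_P^{ren}\iso\IndCoh((\du(P)\times_{\dg}0)/\dP),
\end{equation}
and showed that it takes $\IC^{\si}_{P,0}$ to the dual baby Verma object $\cO(\dP/\dM)$. The extreme cases of (\ref{spectral}) go back to \cite{BF} and \cite{ABG}. The t-exactness of the spectral description was left as a conjecture (\cite{DL}, 1.3.3).

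\sssec{} For $e$ of positive characteristic the category and its t-structure were developed by Achar, Dhillon and Riche \cite{ADR1} for $P=B$, and by Riche and Situ \cite{RS} for any $P$. The costalks of $\IC^{\si}_{B,0}$ and the $\IC$-stalks of $\Bunb_B$ were computed in \cite{ADR1, ADR2} when the characteristic is good for $G$. That computation depends on the Mirkovi\'c--Vilonen conjecture, which holds at good primes \cite{AR, MR} and fails at bad ones \cite{Ju}. The case of bad characteristic is raised as an open question in the introduction of \cite{ADR2}.

\ssec{What is proved here?}

\sssec{} From now on the characteristic of $e$ is arbitrary. Our starting point is an equivalence $\SI_P^{\heartsuit}\iso\Rep(\dP)$ (Theorem~\ref{Th_heart}). This statement was conjectured in \cite{DL, ADR1}, and for $P=B$ in characteristic zero it is due to Gaitsgory. A monoidal version is announced in the introduction of \cite{RS} as forthcoming work, so we claim no priority for it. We include a proof because everything else depends on it.

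\sssec{} Our main result, Theorem~\ref{Th_main}, computes the extensions in $\SI_P$. For any $\dP$-module $A$ and any injective $\dP$-module $\cR$ one has
$$
\Ext^{2n+1}_{\SI_P}(A,\cR)=0,\qquad
\Ext^{2n}_{\SI_P}(A,\cR)\iso\Hom_{\dP}(A,\cR\otimes\Sym^n(\dg/\du(P))),
$$
compatibly with products. There is no hypothesis on $G$, $P$ or $e$. In characteristic zero this is the formula predicted by (\ref{spectral}). At bad primes it is, to our knowledge, new even for $P=G$, where it gives a spectral sequence
$$
H^i(\dG,\Sym^n\dg)\Longrightarrow H^{i+2n}(BG,e).
$$

\sssec{} We identify $\IC^{\si}_{P,\eta}$ with a coinduced $\dP$-module for every $\eta$ (Corollary~\ref{Cor_IC}). We then express its $!$-restrictions to the strata through $\Sym(\du(P^-))$ (Corollary~\ref{Cor_costalks}).

\sssec{} The geometric input is Theorem~\ref{Th_Zastava}. It shows that the formula of \cite{FFKM, BFGM} for the $\IC$-stalks of Zastava spaces and of $\Bunb_B$ holds over every $e$, which answers the question of \cite{ADR2}. The proof uses neither the decomposition theorem nor parity sheaves.

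\sssec{The spectral description} In characteristic zero we prove that $\Xi$ is t-exact (Theorem~\ref{Th_texact}). In view of the main theorem, one would like (\ref{spectral}) to hold over every field. This is false: Theorem~\ref{Th_Spin} gives a counterexample with $G=P=\Spin(12)$ in characteristic $2$.

We do not construct an equivalence of DG-categories in positive characteristic. We also leave open whether (\ref{spectral}) becomes true in general once $\du(P)\times_{\dg}0$ is replaced by $U(\dP)\times_{\dG}1$.

\sssec{Sources of the methods} The colimits in Section~\ref{Sect_SI} are of the Drinfeld--Pl\"ucker type used in \cite{Ga, DL}. The stratification in Section~\ref{Sect_Zastava} is a version in families of the one used by Kamnitzer \cite{Ka} to parametrize MV cycles. The dimension estimates there come from \cite{FFKM, BFGM}, and the sheaf $\cU^\gamma$ is the enveloping algebra sheaf of \cite{BG}, up to normalization. Studying Ext groups through equivariant localization follows \cite{BF, GR}, and the use of the determinant line bundle follows Ginzburg and \cite{YZ}. The invariant used in the counterexample is of the kind found in \cite{Fe, BW}; Totaro \cite{To} used such invariants to study the Hodge cohomology of $B\Spin(n)$.

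\ssec{Conventions and notations}

\sssec{} Fix a prime $\ell$ invertible in $k$. The field $e$ is a finite extension or an algebraic closure of $\mathbb F_\ell$ or $\mathbb Q_\ell$. We use \'etale sheaves as in \cite{ADR1, RS} and ignore Tate twists.

Fix $T\subset B\subset P$, and let $U$ be the unipotent radical of $B$. Write $\Lambda$ for the coweights and $\Lambda^+$, $\Lambda^+_M$ for the dominant coweights of $G$, $M$. Write $\Lambda_{M,ab}$ for the coweights orthogonal to the roots of $M$, and $\Lambda^+_{M,ab}=\Lambda_{M,ab}\cap\Lambda^+$. The order $\le$ on $\Lambda$ is defined by the cone $\Lambda^{pos}$ spanned by the positive coroots. Let $\Lambda_{G,P}=\pi_1(M)$, and let $\bar\lambda\in\Lambda_{G,P}$ be the image of $\lambda$. Set
$$
|\lambda|=\langle\lambda,\check\rho\rangle,\qquad d(\theta)=\langle\theta,2\check\rho-2\check\rho_M\rangle\quad(\lambda\in\Lambda,\ \theta\in\Lambda_{G,P}).
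$$
We call $\lambda$ \emph{deep} if it pairs with every simple root to a large enough number.

\sssec{} The dual groups $\dT\subset\dB\subset\dP\subset\dG$ are taken over $e$, and the roots of $\dB$ are the positive coroots. The nilradicals of the Lie algebras of $\dP$, $\dP^-$, $\dB^-$ are $\du(P)$, $\du(P^-)$, $\du^-$. We write $\Rep$ for the abelian category of all algebraic representations. Set
$$
\sS_P^n=\Sym^n(\dg/\du(P)),\qquad H_T=H^*(BT,e)=\Sym(\dt[-2]).
$$
Let $V^\lambda_!$, $V^\lambda_*$ be the Weyl and dual Weyl modules of $\dG$, and $U^\lambda_!$, $U^\lambda_*$ those of $\dM$. An $\dM$-module has \emph{degree} $\theta$ if all its weights lie over $\theta$. The summand of degree $\theta$ of a module $N$ is $N_\theta$. An $\Ext$ or $\RHom$ without subscript is taken in $\SI_P$.

\section{The parabolic semi-infinite category and its heart}\label{Sect_SI}

\ssec{Recollections}

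\sssec{} The facts in this paragraph and the next two are from (\cite{DL}, Section~3); for arbitrary $e$ see \cite{ADR1, RS}. The category $\SI_P$ is a full subcategory of $Shv(\Gr_G)^{M(\cO)}$, and the inclusion has a left adjoint $\Av_!$. Put $\Sph_M=Shv(\Gr_M)^{M(\cO)}$, and let $\iota:\Gr_M\to\Gr_G$ be the embedding. For $\theta\in\Lambda_{G,P}$ consider
$$
\Gr_M^\theta\xleftarrow{\ \gt\ }\Gr_P^\theta\xrightarrow{\ v\ }\Gr_G.
$$
The boundary of $\Gr_P^\theta$ consists of strata with smaller $d$. The functors $\gt^!,\gt_!$ are inverse equivalences between $Shv(\Gr_M^\theta)^{M(\cO)}$ and $Shv(\Gr_P^\theta)^H$. Define $J:\Sph_M\to\SI_P$ and $\CT,\CT^!:\SI_P\to\Sph_M$ on the $\theta$-component by
$$
J=v_!\gt^![-d(\theta)],\qquad \CT^\theta=\gt_!v^*[d(\theta)],\qquad \CT^{!,\theta}=\gt_!v^![d(\theta)].
$$
Then $\CT^!$ is right adjoint to $J$, $\CT\circ J=\id$, and $J(K)=\Av_!\iota_*K[-d(\theta)]$. The formula for $\CT$ makes sense on all of $Shv(\Gr_G)^{M(\cO)}$, and $\CT\circ\Av_!=\CT$.

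For $\nu\in\Lambda_M^+$ let $\Delta^\nu$ be the image under $J$ of the $!$-extension of the constant perverse sheaf on $\Gr_M^\nu$. These objects generate $\SI_P^{\le0}$ under colimits and extensions. The t-structure is compatible with filtered colimits.

\sssec{} The category $\Sph_G$ acts on $\SI_P$ on the right. The category $\Sph_M$ acts on the left, the action of its $\theta$-component being shifted by $[-d(\theta)]$. These actions commute with each other and with $\Av_!$, and $J$, $\CT$ are $\Sph_M$-linear.

We often omit the Satake functors \cite{MV} from the notation. On $\Rep(\dG)$ the functor $\CT$ is the restriction to $\dM$ (see \cite{BR}). Put
$$
a(V)=\Av_!\Sat(V)=\Delta^0*V,\qquad\text{so that}\qquad J(N)*V=N*a(V).
$$

\sssec{} Let $I_P\subset G(\cO)$ be the preimage of $P$. The \emph{Raskin equivalence} says that $\Av_!:Shv(\Gr_G)^{I_P}\to\SI_P$ is an equivalence (\cite{DL}, Proposition~3.1.7, and \cite{RS}). Write $L_\nu$ for the centralizer of $\nu$ in $M$.

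\begin{Lm}\label{Lm_Raskin}
Let $\cG\in\Sph_G$. Let $K\in\Sph_M$ be constructible and supported on orbits $\Gr_M^\nu$ with $\nu\in\Lambda^+$ over $\theta$. Then
$$
\RHom_{M(\cO)}(\iota_*K[-d(\theta)],\cG)\iso\RHom(J(K),\Av_!\cG).
$$
In particular, $\RHom(\Delta^\nu,\Av_!\cG)=\RG_{L_\nu}(i^!_{t^\nu}\cG[2|\nu|])$ for $\nu\in\Lambda^+$.
\end{Lm}
\begin{proof}
We may assume that $K$ is extended by zero from one orbit $\Gr_M^\nu$. The group $U(P^-)(\cO)$ fixes $t^\nu$. So the affine fibration $U(P)(\cO)\Gr_M^\nu$ over $\Gr_M^\nu$ is an $I_P$-orbit, and the $!$-average $K'$ of $\iota_*K$ along $U(P)(\cO)$ is $I_P$-equivariant. Replacing $\iota_*K$ by $K'$ changes neither side. Now apply the Raskin equivalence.
\end{proof}

\sssec{} Call a finite-dimensional $\dM$-module \emph{dominant} if the highest weights of its composition factors lie in $\Lambda^+$. Subtracting positive coroots of $M$ does not decrease the pairing with the simple roots outside $M$. So the Satake sheaf of a dominant module is supported on orbits $\Gr_M^\nu$ with $\nu\in\Lambda^+$. For the same reason, given any finite-dimensional $N$, the module $N\otimes U_!^\lambda$ is dominant for $\lambda$ deep, and $N\otimes e^\lambda$ is dominant for a suitable $\lambda\in\Lambda^+_{M,ab}$.

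\begin{Cor}\label{Cor_key}
Let $\lambda\in\Lambda^+$, and let $N$ be dominant of degree $\theta\ne\bar\lambda$. Then $\Ext^n(J(N),a(V_*^\lambda))=0$ for $n\le1$.
\end{Cor}
\begin{proof}
The object $J(N)$ is an extension of objects $\Delta^\nu[j]$ with $j\ge0$ and $\lambda\ne\nu\in\Lambda^+$. By (\cite{MV}, 13.1), $\Sat(V_*^\lambda)$ is ${}^pH^0$ of a $*$-extension from $\Gr_G^\lambda$. So its $!$-restriction to any other orbit lies in perverse degrees $\ge2$. Apply Lemma~\ref{Lm_Raskin}.
\end{proof}

\ssec{Objects of finite length}

\sssec{} Let $\SI_P^c$ be the triangulated subcategory generated by the $J(N)$ with $\dim N<\infty$. It contains the $\Delta^\nu$ and the $\Av_!$ of any constructible complex. For $\cF\in\SI_P$ let $\cF_{\ge m}$ be the $!$-extension of its restriction to the open union of the strata with $d(\theta)\ge m$. For $\cF\in\SI_P^c$ this is a finite filtration, with successive quotients $\oplus_{d(\theta)=m}J(\CT^\theta\cF)$.

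Let $\cA\subset\SI_P^c$ consist of the objects $\cF$ with $\CT(\cF)$ perverse. It is stable under the actions of finite-dimensional $\dM$- and $\dG$-modules.

\begin{Pp}\label{Pp_A}
i) $\cA$ is the heart of a bounded t-structure on $\SI^c_P$. It has finite length, and its simple objects are the $J(L)$ with $L$ simple. The functor $\CT:\cA\to\Rep(\dM)$ is exact and faithful.\\
ii) For $A\in\SI_P^c$ the functor $\Ext^n(A,-)$ commutes with filtered colimits in $\SI_P^{\ge0}$. One has $\SI_P^\heartsuit=\Ind(\cA)$.
\end{Pp}
\begin{proof}
\Step1 Let $N,N'$ have degrees $\theta,\theta'$. We claim that $\Ext^n(J(N),J(N'))$ vanishes for $n<0$, and also for $n=0$ if $\theta\ne\theta'$. Put $m=d(\theta')-d(\theta)$. If $\theta=\theta'$, these are Ext groups of perverse sheaves in $\Sph_M$. If $\theta\ne\theta'$ and $m\le0$, they all vanish for reasons of support.

For $m>0$ argue by induction on $m$. Choose $\lambda\in\Lambda^+_{M,ab}$ such that $N_1=e^\lambda\otimes N'^*\otimes N$ is dominant. By adjunction our group is $\Ext^n(J(N_1),\Delta^\lambda)$. The filtration gives a triangle $\Delta^\lambda\to a(V_*^\lambda)\to\cF$, where $\cF$ is an extension of objects $J(N'')$ of degrees $\theta''$ with $d(\theta'')<d(\bar\lambda)$. For $n\le0$ the group $\Ext^{n-1}(J(N_1),\cF)$ vanishes by induction, and $\Ext^n(J(N_1),a(V_*^\lambda))$ vanishes by Corollary~\ref{Cor_key}. The claim follows.

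\Step2 So the objects $J(L)$ have no negative extensions and satisfy Schur's lemma. By the usual d\'evissage they are the simple objects of a finite length heart of a bounded t-structure on $\SI_P^c$. The functor $\CT$ sends them to simple perverse sheaves, so it is t-exact and conservative. This gives i), as well as $\cA\subset\SI_P^\heartsuit$.

\Step3 It suffices to check the first claim of ii) for $A=\Delta^\nu$. In that case we are taking the equivariant cohomology of costalks which are uniformly bounded below, and the claim is clear.

By the definition of the t-structure, a nonzero object of $\SI_P^\heartsuit$ receives a nonzero map from some $J(L)$. Hence $J(L)$ remains simple in $\SI_P^\heartsuit$. Given $\cF\in\SI_P^\heartsuit$, let $\cF'$ be the union of its subobjects lying in $\cA$. If $\cF/\cF'\neq0$, it contains some $J(L)$. The resulting class in $\Ext^1(J(L),\cF')$ comes from a subobject of $\cF'$ lying in $\cA$. This produces a subobject of $\cF$ lying in $\cA$ and not contained in $\cF'$, which is absurd.
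\end{proof}

\sssec{Weight functors}\label{Sect_wt} Let $S^\mu$ be the $U(F)$-orbit of $t^\mu$. For a $T$-equivariant complex $\cF$ put
$$
\sW_\mu(\cF)=\RG_c(S^\mu,\cF)[2|\mu|]\in Shv(pt)^T,\qquad \sW=\oplus_\mu\sW_\mu.
$$
By base change, $\sW$ is the composition of $\CT$ with the same functor for $M$. So for $A\in\SI_P^\heartsuit$ the complex $\sW(A)$ is a $\Lambda$-graded vector space $\omega(A)$ placed in degree zero. We get maps, compatible with composition,
$$
\wt:\Ext^n(A,A')\to\Hom_{\dT}(\omega(A),\omega(A')\otimes H_T^n).
$$

For $\cG\in\Sph_G$ there is an isomorphism, functorial in both variables,
\begin{equation}\label{fusion}
\sW(\cF*\cG)\iso\sW(\cF)\otimes\sW(\cG).
\end{equation}
It is constructed as in (\cite{MV}, Proposition~6.4). Take the convolution Grassmannian with a first modification at $0$ and a second one at a variable point of $\bA^1$. Forming the twisted product of $\cF$ and $\cG$ on it requires only the equivariance of $\cG$. Restrict this complex to the preimage of the relative semi-infinite orbit of index $\mu$, and take its $!$-direct image to $\bA^1$. That preimage is stratified by twisted products of $S^{\mu_1}$ and $S^{\mu_2}$ with $\mu_1+\mu_2=\mu$, and each stratum contributes a constant complex. So the direct image is constant, and its fibres at $0$ and $1$ are the two sides of (\ref{fusion}). For spherical perverse sheaves this is the usual tensor structure on the fibre functor.

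\ssec{Identification of the heart}

\sssec{} For $\mu\in\Lambda$ set $\cR_\mu=\coind_{\dT}^{\dP}e^\mu$. This is an injective $\dP$-module, and $\cO(\dP)=\oplus_\mu\cR_\mu$. Its part of degree $\bar\mu$ is $\coind_{\dT}^{\dM}e^\mu$, and it consists of the functions which factor through $\dM$. All the other degrees occurring in $\cR_\mu$ are smaller.

Fix a regular $\lambda_0\in\Lambda^+$. We claim that $\cR_\mu$ is an increasing union
\begin{equation}\label{colimit}
\cR_\mu=\colim_{\lambda\in\ZZ_{>0}\lambda_0}\ (U_!^\lambda)^*\otimes V_*^{\lambda+\mu}.
\end{equation}
Indeed, the term with index $\lambda$ is the space of sections of the line bundle $\cL(-\lambda,\lambda+\mu)$ on $\dP/\dB\times\dG/\dB^-$. The map $U_!^{\lambda_0}\to V_*^{\lambda_0}$ gives a $\dP$-invariant section of $\cL(-\lambda_0,\lambda_0)$. This section is nonzero exactly on the pairs of opposite Borel subgroups, that is, on the open orbit $\dP/\dT$. Inverting it gives (\ref{colimit}).

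\begin{Thm}\label{Th_heart}
There is an equivalence $\SI_P^\heartsuit\iso\Rep(\dP)$ under which $\CT$ is the restriction to $\dM$, $J$ is the inflation from $\dM$, and $-*V$ is $-\otimes V$.
\end{Thm}
\begin{proof}
\Step1 The functor $\omega$ is exact and faithful on $\cA$. So it identifies $\SI^\heartsuit_P$ with the category of comodules over a coalgebra $C$. The functors $a$ and $\CT$ give maps of coalgebras $\cO(\dG)\xrightarrow{\phi}C\to\cO(\dM)$, whose composition is the restriction.

The coideal $\ker\phi$ is an ideal. To see this, take the matrix coefficient of $x\in V$, $x^*\in V^*$. It lies in $\ker\phi$ if and only if there is a subobject $A\subset a(V)$ such that $\omega(A)$ contains $x$ and is killed by $x^*$. In that case, for any $V'$, the subobject $A*V'\subset a(V\otimes V')$ has underlying space $\omega(A)\otimes V'$ by (\ref{fusion}). So the product with any matrix coefficient of $V'$ lies in $\ker\phi$.

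Thus $\phi(\cO(\dG))=\cO(Q)$ for a closed submonoid scheme $\dM\subset Q\subset\dG$, which is automatically a subgroup. The category $\Rep(Q)$ is a full subcategory of $\SI_P^\heartsuit$ closed under subquotients, and on it $-*V$ is the tensor product.

The subobjects $a(V)_{\ge m}$ show that $Q$ preserves the filtration of every $V$ defined by the cocharacter $2\check\rho-2\check\rho_M$. Hence $Q\subset\dP$. Let $N$ be an $\dM$-module of a single degree. Its inflation to $Q$ is an object whose $*$-restriction is nonzero on only one stratum, so it equals $J(N)$.

\Step2 View $\cR_\mu$ as an object of $\SI_P^\heartsuit$ by restricting it to $Q$. By (\ref{colimit}) and Proposition~\ref{Pp_A}, for a simple $\dM$-module $L$ one has
\begin{equation}\label{ext_colimit}
\Ext^n(J(L),\cR_\mu)=\colim_\lambda\Ext^n(J(U_!^\lambda\otimes L),a(V_*^{\lambda+\mu})).
\end{equation}
If the degree of $L$ is not $\bar\mu$, this vanishes for $n\le1$ by Corollary~\ref{Cor_key}. If the degree is $\bar\mu$, then $\Gr_P^{\bar\mu}$ is open in the support of $\cR_\mu$, and so
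$$
\Ext^1(J(L),\cR_\mu)=\Ext^1_{\dM}(L,\coind_{\dT}^{\dM}e^\mu)=0.
$$
Hence $\cR_\mu$ is injective in $\SI_P^\heartsuit$. Every simple object embeds in some $\cR_\mu$. So every object of $\cA$ embeds in a sum of these, and $\Rep(Q)=\SI_P^\heartsuit$.

\Step3 The ideal of $Q$ in $\cO(\dP)$ is a direct sum of $Q$-submodules $\mathfrak a_\mu\subset\cR_\mu$. Since $\dM\subset Q$, the part of $\mathfrak a_\mu$ of degree $\bar\mu$ is zero. By Step~2 the socle of the $Q$-module $\cR_\mu$ lies in degree $\bar\mu$. Hence $\mathfrak a_\mu=0$ and $Q=\dP$.
\end{proof}

From now on we identify $\SI_P^\heartsuit$ with $\Rep(\dP)$.

\begin{Lm}\label{Lm_recognition}
Let $A\in\Rep(\dP)$ and $\theta\in\Lambda_{G,P}$. Assume $\Ext^n(J(L),A)=0$ for $n\le1$ and all simple $L$ of degree different from $\theta$. Then $A\iso\coind_{\dM}^{\dP}A_\theta$.
\end{Lm}
\begin{proof}
The projection $A\to A_\theta$ induces a map $A\to\coind_{\dM}^{\dP}A_\theta$, which is bijective in degree $\theta$. By the hypothesis, its kernel and then its cokernel have zero socle.
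\end{proof}

\sssec{} Let $\eta\in\Lambda_M^+$. As in (\cite{DL}, Section~4.1), with dual Weyl modules in place of the irreducible ones, put
$$
\IC^{\si}_{P,\eta}=\colim_{\lambda\in\Lambda^+_{M,ab},\ \lambda+\eta\in\Lambda^+}\ \Delta^{-\lambda}*V_*^{\lambda+\eta}.
$$
The transition maps come from $\Delta^{\lambda'}\to a(V_*^{\lambda'})$ and $V_*^{\lambda'}\otimes V_*^{\lambda+\eta}\to V_*^{\lambda'+\lambda+\eta}$.

\begin{Cor}\label{Cor_IC}
One has $\IC^{\si}_{P,\eta}\iso\coind_{\dM}^{\dP}U_*^\eta$.
\end{Cor}
\begin{proof}
In degree $\bar\eta$ each term of the colimit equals $U_*^\eta$, and the transition maps are isomorphisms there. Corollary~\ref{Cor_key} gives the hypothesis of Lemma~\ref{Lm_recognition}.
\end{proof}

\section{The $\IC$-sheaf of the Zastava space}\label{Sect_Zastava}

In this section $P=B$ and $[G,G]$ is simply-connected.

\ssec{Recollections}

\sssec{} For $\gamma=\sum m_i\alpha_i\in\Lambda^{pos}$ put $\bA^\gamma=\prod_i\Sym^{m_i}\bA^1$. Let $\pi:Z^\gamma\to\bA^\gamma$ be the Zastava space of $X=\mathbb P^1$, restricted to divisors in $\bA^1$. We use the following standard facts \cite{BFGM, MV}.

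\smallskip\noindent (Z1) The map $\pi$ factorizes and commutes with the translations of $\bA^1$. There is a dense smooth open $\mathring Z^\gamma\subset Z^\gamma$ of dimension $2|\gamma|$. It classifies the maps $f:X\to U\backslash(G/B^-)$ of degree $\gamma$ sending $\infty$ to the open point. Write $\mathring\pi$ for the restriction of $\pi$ to it.

\smallskip\noindent (Z2) A $\mathbb G_m$-action contracts $Z^\gamma$ onto a section $\gs$ of $\pi$, so $\gs^!\IC_{Z^\gamma}=\pi_!\IC_{Z^\gamma}$. For $\gamma\ne0$ this section misses $\mathring Z^\gamma$.

\smallskip\noindent (Z3) Let $S_-^\mu$ be the $U^-(F)$-orbit of $t^\mu$. The fibre of $\pi$ over $\gamma\cdot0$ is $\mathfrak F^\gamma=\bar S^0\cap S_-^{-\gamma}$, and $\gs(\gamma\cdot0)=t^{-\gamma}$. The fibre is stratified by the $S^{-\gamma'}\cap S_-^{-\gamma}$ with $0\le\gamma'\le\gamma$, of dimension $|\gamma-\gamma'|$. The stratum with $\gamma'=0$ is $\mathfrak F^\gamma\cap\mathring Z^\gamma$.

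\smallskip\noindent (Z4) A shift of the $!$-pullback of $\IC_{\Bunb_U}$ to $\Gr_G$ is an object $\cI\in\SI_B$ supported on $\bar S^0$. For every $\gamma$, the complexes $\cI$ and $\IC_{Z^\gamma}[2|\gamma|]$ have the same $!$-restriction to $\mathfrak F^\gamma$.

\smallskip For (Z4) see (\cite{Ga}, Propositions~3.5.2 and 3.6.5) and (\cite{DL}, Sections~4.2--4.3). The proofs only use that $\IC$-sheaves are preserved by smooth pullback, so they apply to any $e$; see also \cite{ADR2}.

\ssec{A geometric PBW filtration}

\sssec{} Fix a reduced expression $w_0=s_{i_1}\cdots s_{i_r}$. The coroots $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ enumerate the positive coroots. A \emph{Kostant partition} $\kappa\vdash\gamma$ is a tuple $(n_j)\in\ZZ_{\ge0}^r$ with $\sum n_j\beta_j=\gamma$. Put $\#\kappa=\sum n_j$ and $\bA^\kappa=\prod_j\Sym^{n_j}\bA^1$. Let $\sigma_\kappa:\bA^\kappa\to\bA^\gamma$ be the finite map $(E_j)\mapsto\sum\beta_jE_j$. Set
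$$
\cU^\gamma=R^{2|\gamma|}\mathring\pi_!\,e.
$$

\begin{Pp}\label{Pp_PBW}
The sheaf $\cU^\gamma$ has a filtration whose successive quotients are the sheaves $(\sigma_\kappa)_*e$ for $\kappa\vdash\gamma$, each occurring once.
\end{Pp}
\begin{proof}
Let $Y$ be the Bott--Samelson variety. It classifies sequences of Borel subgroups $B=B_0,B_1,\dots,B_r$ such that $B_{j-1}$ and $B_j$ are equal or in relative position $s_{i_j}$. Let $m:Y\to G/B^-$ be the map given by $B_r$. The divisors $D_j=\{B_{j-1}=B_j\}$ are smooth, have normal crossings, and have irreducible intersections. The group $U$ acts simply transitively on the complement of $D=\sum D_j$.

For a dominant weight $\check\lambda$ let $\cL_{\check\lambda}$ be the line bundle on $G/B^-$ having a $U$-invariant section $\varphi_{\check\lambda}$ of weight $\check\lambda$. The Chevalley formula and (\cite{BK}, Proposition~2.2.2) give
\begin{equation}\label{BS}
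\on{div}(m^*\varphi_{\check\lambda})=\sum_j\langle\beta_j,\check\lambda\rangle D_j,\qquad
\det T_Y(-\log D)\iso m^*\cL_{\check\rho}.
\end{equation}

Let $Z^\kappa$ classify the maps $f:X\to U\backslash Y$ which send $\infty$ to the open point and satisfy $\deg f^*D_j=n_j$. Define $p_\kappa:Z^\kappa\to\bA^\kappa$ by $f\mapsto(f^*D_j)$. By (\ref{BS}), composing with $m$ gives a map $Z^\kappa\to\mathring Z^\gamma$ lying over $\sigma_\kappa$.

\Step1 \emph{The $Z^\kappa$ stratify $\mathring Z^\gamma$.} A point of $\mathring Z^\gamma$ lifts uniquely to $U\backslash Y$ away from its divisor. The lift extends uniquely to $X$, because $Y$ is proper. So the map $\sqcup_\kappa Z^\kappa\to\mathring Z^\gamma$ is bijective on field-valued points.

Over $\mathring Z^\gamma$, each of the $r$ Borel reductions given by the lift is defined away from the divisor. After a twist by a large multiple of that divisor, it extends to a generalized reduction. This gives $r$ maps $\mathring Z^\gamma\to\Bunb_B$. The degrees of the saturated reductions determine $\kappa$, and conversely. So $Z^\kappa$ is the preimage of a product of strata for the stratification of $\Bunb_B$ by the degree of the defect (\cite{BFGM}, Section~1). In particular, the $Z^\kappa$ can be ordered so that their successive unions are open.

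\Step2 \emph{The map $p_\kappa$ is smooth of relative dimension $|\gamma|$.} It is obtained by taking maps from $X$ to the two sides of the smooth morphism $U\backslash Y\to(\bA^1/\mathbb G_m)^r$ defined by the $D_j$. The relative tangent complex of this morphism is
$$
\on{Lie}(U)\otimes\cO_Y\to T_Y(-\log D),
$$
placed in degrees $-1,0$. This is a map of vector bundles of rank $r$ which is invertible off $D$. So its pullback by $f$ is a torsion sheaf $\mathcal T$ on $X$, placed in degree $0$. Since $H^1(X,\mathcal T)=0$, the map $p_\kappa$ is smooth, and its relative dimension is the length of $\mathcal T$. The first bundle has degree zero on $X$. By (\ref{BS}) the length is therefore $\deg f^*m^*\cL_{\check\rho}=|\gamma|$.

\Step3 \emph{The geometric fibres of $p_\kappa$ are nonempty and irreducible.} By Beauville--Laszlo gluing, the fibre over $(E_j)$ is a product over the points $x$ in the support of $\sum E_j$. The factor at $x$ is the quotient by $U(\cO_x)$ of the space of arcs in $Y$ whose order of contact with each $D_j$ is the multiplicity $n_{j,x}$ of $x$ in $E_j$. This space of arcs fibres over a dense open subset of $\cap_{n_{j,x}>0}D_j$, and its fibres are products of affine spaces and tori. So it is nonempty and irreducible.

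\Step4 By Steps 2 and 3, the trace map $R^{2|\gamma|}(p_\kappa)_!e\to e$ is an isomorphism. So the stratum $Z^\kappa$ contributes $(\sigma_\kappa)_*e$ to $R^{2|\gamma|}\mathring\pi_!e$. For a variety of dimension $\le|\gamma|$, the group $H_c^{2|\gamma|}$ has a basis indexed by the components of dimension $|\gamma|$. Hence the excision sequences are short exact in degree $2|\gamma|$, as one sees on stalks. They give the required filtration.
\end{proof}

\ssec{Computation of the costalks}

\sssec{} Let $c_\gamma$ be the costalk of $\IC_{Z^\gamma}$ at $t^{-\gamma}$.

\begin{Thm}\label{Th_Zastava}
For any $e$ one has $\gs^!\IC_{Z^\gamma}\iso\cU^\gamma$ and $c_\gamma\iso\oplus_{\kappa\vdash\gamma}\,e[-2\#\kappa]$.
\end{Thm}
\begin{proof}
The case $\gamma=0$ is trivial, so let $\gamma\ne0$. Put $\mathcal B=\gs^!\IC_{Z^\gamma}=\pi_!\IC_{Z^\gamma}$.

\Step1 By (Z2), $\mathcal B$ lies in perverse degrees $\ge1$. Its $!$-restriction to the diagonal $\bA^1\subset\bA^\gamma$ is translation invariant, so it lies in usual degrees $\ge0$. Hence $c_\gamma$ lies in degrees $\ge2$. This holds for every nonzero $\gamma$.

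\Step2 The stalk of $\mathcal B$ at $\gamma\cdot0$ is dual to the cohomology of the $!$-restriction of $\IC_{Z^\gamma}$ to $\mathfrak F^\gamma$. By (Z4), the $!$-restriction of $\cI$ to $S^{-\gamma'}$ is $\omega_{S^{-\gamma'}}\otimes c_{\gamma'}[2|\gamma'|]$. So the stratum of index $\gamma'$ contributes
$$
\RG(S^{-\gamma'}\cap S_-^{-\gamma},\omega)\otimes c_{\gamma'}[-2|\gamma-\gamma'|],
$$
where $\omega$ is the dualizing complex. This lies in degrees $\ge0$ for $\gamma'=0$, and in degrees $\ge2$ otherwise. Consequently, at the points of the diagonal, $\mathcal B$ lies in usual degrees $\le0$, and the natural map $\cU^\gamma\to\mathcal H^0(\mathcal B)$ is an isomorphism.

\Step3 By factorization and induction on $\gamma$, we have $\mathcal B=\cU^\gamma$ off the diagonal. So there is a triangle $\mathcal K\to\mathcal B\to\cU^\gamma$, where $\mathcal K$ is supported on the diagonal and lies in usual degrees $\le-1$. Thus $\mathcal K$ lies in perverse degrees $\le0$.

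On the other hand, $(\sigma_\kappa)_*e$ lies in perverse degree $\#\kappa\ge1$. By Proposition~\ref{Pp_PBW}, $\cU^\gamma$ lies in perverse degrees $\ge1$. So does $\mathcal B$, and therefore so does $\mathcal K$. Hence $\mathcal K=0$.

\Step4 The fibre of $\sigma_\kappa$ over $\gamma\cdot0$ is a single point of the smooth variety $\bA^\kappa$. So the costalk of $(\sigma_\kappa)_*e$ there is $e[-2\#\kappa]$. These degrees are even, so the filtration of Proposition~\ref{Pp_PBW} gives the formula for $c_\gamma$.
\end{proof}

\begin{Cor}
For any smooth projective curve, consider a point of $\Bunb_B$ with defect $\sum_i\gamma_ix_i$, where the $x_i$ are distinct. Let $b$ be the dimension of $\Bun_B$ at its saturation. For any $e$, the stalk of $\IC_{\Bunb_B}$ at this point is
$$
\Big(\bigotimes_i\ \bigoplus_{\kappa\vdash\gamma_i}e[2\#\kappa]\Big)[b].
$$
\end{Cor}
\begin{proof}
In the smooth topology, $\Bunb_B$ is equivalent near this point to $\prod_iZ^{\gamma_i}$ near $(t^{-\gamma_i})$; see \cite{BFGM, ADR2}. Apply Theorem~\ref{Th_Zastava} and Verdier duality.
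\end{proof}

\begin{Cor}\label{Cor_Borel}
One has $\cI\iso\cR_0=\IC^{\si}_{B,0}$. For $\nu,\mu\in\Lambda$ there is an isomorphism of graded $H_T$-modules
$$
\Ext^*_{\SI_B}(\Delta^\nu,\cR_\mu)\iso H_T\otimes\Sym(\du^-[-2])_{\nu-\mu}.
$$
\end{Cor}
\begin{proof}
By Braden's theorem (\cite{DL}, Lemma~3.2.2) and (Z4), $\sW_{-\gamma}(\cI)$ is dual to the stalk of $\mathcal B$ at $\gamma\cdot0$. So it is finite-dimensional and lies in degree $0$. Hence $\cI=\colim_m\cI_{\ge m}$ is a filtered colimit of objects of $\cA$.

The graded module $\Ext^*(\Delta^{-\gamma},\cI)$ is the $T$-equivariant cohomology of $c_\gamma$. Since $c_\gamma$ is even, this module is $H_T\otimes H^*(c_\gamma)$. Now Lemma~\ref{Lm_recognition} gives $\cI\iso\cR_0$. The last formula follows by translating by $t^\mu$.
\end{proof}

\section{Extensions in $\SI_P$}

\ssec{Main theorem}

\sssec{} Let $\pr:\dg\to\dt$ be the $\dT$-equivariant projection. It factors through $\dg/\du(P)$, so it induces a map
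$$
\epsilon:\Hom_{\dP}(A,\cR\otimes\sS^n_P)\to\Hom_{\dT}(A,\cR\otimes H_T^{2n}).
$$

\begin{Thm}\label{Th_main}
Let $G$, $P$ and $e$ be arbitrary. For $A,\cR\in\Rep(\dP)$ with $\cR$ injective, one has $\Ext^{2n+1}(A,\cR)=0$ and a functorial isomorphism
$$
\Ext^{2n}(A,\cR)\iso\Hom_{\dP}(A,\cR\otimes\sS_P^n).
$$
It takes $\wt$ to $\epsilon$. It takes the composition of extensions with injective targets to the product in $\sS_P$.
\end{Thm}

The proof is given in Section~\ref{Sect_proof}. An injective resolution of $A'$ yields the following.

\begin{Cor}\label{Cor_ss}
For $A,A'\in\Rep(\dP)$ there is a spectral sequence
$$
E_2^{i,2n}=\Ext^i_{\dP}(A,A'\otimes\sS_P^n)\Longrightarrow\Ext^{i+2n}(A,A'),
$$
whose odd rows vanish.
\end{Cor}

\ssec{Costalks of spherical sheaves}

\sssec{} For $\lambda,\nu\in\Lambda^+$ put $c(\lambda,\nu)=i^!_{t^\nu}\Sat(V_*^\lambda)[2|\nu|]$. Let $h$ be the largest height of a positive coroot. At bad primes $c(\lambda,\nu)$ can have odd cohomology \cite{Ju}. The next result shows that this does not happen in a stable range.

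\begin{Pp}\label{Pp_stable}
i) If $H^n(c(\lambda,\nu))\ne0$, then $\nu\le\lambda$ and $|\lambda-\nu|\le hn/2$.\\
ii) If every $\mu$ with $\nu\le\mu\le\lambda$ is dominant, then $H^*(c(\lambda,\nu))\iso\Sym(\du^-[-2])_{\nu-\lambda}$ as graded vector spaces.
\end{Pp}
\begin{proof}
The complex $c(\lambda,\nu)$ does not change under a central extension of $G$ by a torus. So we may assume $[G,G]$ simply-connected. By Lemma~\ref{Lm_Raskin} for $P=B$,
$$
H_T^*(c(\lambda,\nu))=\Ext^*_{\SI_B}(\Delta^\nu,V_*^\lambda).
$$
We compute the right side with the minimal injective resolution of the $\dB$-module $V^\lambda_*$. Its $i$-th term contains $\cR_\mu$ with multiplicity space $\Ext^i_{\dB}(e^\mu,V_*^\lambda)$. We claim that if this space is nonzero, then
\begin{itemize}
\item[a)] $\mu\le\lambda$, and $i=0$ in the case $\mu=\lambda$;
\item[b)] $\lambda\le\mu^+$, where $\mu^+$ is the dominant $W$-conjugate of $\mu$.
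\end{itemize}
Part a) holds because the weights of $H^i(\check U,e)$ are $\le0$, and are nonzero for $i>0$ (\cite{Ja}, II.4.10). For b), note that
$$
\Ext^*_{\dB}(e^\mu,V_*^\lambda)=\Ext^*_{\dG}(V_!^{-w_0\lambda},R\coind_{\dB}^{\dG}e^{-\mu}).
$$
By strong linkage (\cite{Ja}, II.6.13), the composition factors of $R^j\coind_{\dB}^{\dG}e^{-\mu}$ have highest weights $\le-w_0\mu^+$. Moreover, a Weyl module has no extensions of any degree into a simple module, unless the highest weight of the latter is at least its own (\cite{Ja}, II.6.20). This proves b).

For i), we may take $n$ minimal. Then $H^n_T(c(\lambda,\nu))\ne0$. By Corollary~\ref{Cor_Borel}, some $\mu$ occurring in the resolution is such that $\mu-\nu$ is a sum of at most $n/2$ positive coroots. Writing $\mu^+=w\mu$, we get $\lambda\le w\mu\le\nu+w(\mu-\nu)$. Hence $|\lambda-\nu|\le hn/2$.

In the situation of ii), only the $\mu$ with $\nu\le\mu\le\lambda$ can contribute. These are dominant, so a) and b) leave only $\mu=\lambda$, $i=0$. Thus $H_T^*(c(\lambda,\nu))=\Ext^*(\Delta^\nu,\cR_\lambda)$. This is a free $H_T$-module by Corollary~\ref{Cor_Borel}, and ii) follows.
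\end{proof}

\ssec{An upper bound}

\sssec{} We put $\sS_P^{n/2}=0$ for odd $n$. If the center of $G$ is connected (as a scheme), then no root of $G$ vanishes in $H_T^2$, and $[\dG,\dG]$ is simply-connected.

\begin{Lm}\label{Lm_finite}
Fix $\mu\in\Lambda$ and $n\ge0$, and let $\lambda$ be deep.\\
i) The dimension of $\Ext^n(J(U_!^\lambda),a(V_*^{\lambda+\mu}))$ is at most $\dim(\sS_P^{n/2})_{-\mu}$.\\
ii) If $P=G$ and the center of $G$ is connected, then $\wt$ is injective on this space.
\end{Lm}
\begin{proof}
i) Put $\cF=\Sat_M(U_!^\lambda)$ and $\cG=\Sat(V_*^{\lambda+\mu})$. By Lemma~\ref{Lm_Raskin}, our space is $\Ext^n_{M(\cO)}(\iota_*\cF[-d(\bar\lambda)],\cG)$. Filter $\cF$ by its $*$-restrictions to the orbits $\Gr_M^\nu$; all the $\nu$ that occur lie in $\Lambda^+$. The Verdier dual of $\cF$ is $\Sat_M(U_*^\lambda)$. So the orbit $\Gr^\nu_M$ contributes
\begin{equation}\label{contribution}
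H^*_{L_\nu}\big(c_M(\lambda,\nu)\otimes c(\lambda+\mu,\nu)\big),
\end{equation}
where $c_M$ is the analog of $c$ for $M$.

By Proposition~\ref{Pp_stable}~i), this vanishes in degree $n$ unless $\lambda+\mu-\nu$ lies in a finite set which does not depend on $\lambda$. For $\lambda$ deep, the remaining $\nu$ have $L_\nu=T$, and Proposition~\ref{Pp_stable}~ii) applies to both factors. Let $\du_M$ be the nilradical of the Lie algebra of $\dB\cap\dM$. Then (\ref{contribution}) has the graded dimension of
$$
\Sym(\dt[-2])\otimes\Sym(\du_M[-2])_{\lambda-\nu}\otimes\Sym(\du^-[-2])_{\nu-\lambda-\mu}.
$$
Now sum over $\nu$, and use that $\dg/\du(P)=\dt\oplus\du_M\oplus\du^-$ as a $\dT$-module.

ii) Let $0\neq x\in\Ext^n(\cF,\cG)$. In a finite closed union of orbits containing both supports, choose a minimal open union of orbits $\Omega$ with $x|_\Omega\neq0$. Let $i:\Gr_G^\nu\to\Omega$ be a closed orbit. Then $x|_\Omega$ comes from a nonzero $y:i^*\cF\to i^!\cG[n]$.

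So $\nu$ contributes to (\ref{contribution}) in degree $n$. Hence $L_\nu=T$, and the stalks of $i^*\cF$ and $i^!\cG$ at $t^\nu$ are sums of shifts of the constant sheaf on $BT$. Thus $y$ is a nonzero map of free $H_T$-modules, and it stays nonzero when the roots are inverted.

Every point of $\Gr_G$ which is not $T$-fixed has its stabilizer in the kernel of a root. By the localization theorem, the maps
$$
(i^!\cG)_{t^\nu}\to\cG_{t^\nu},\qquad \RG_c(S^\nu,\cF)\to\cF_{t^\nu},\qquad\RG_c(S^\nu,\cG)\to\cG_{t^\nu}
$$
become isomorphisms on equivariant cohomology when the roots are inverted. The stalk of $x$ at $t^\nu$ is the composition of $y$ with the first map. So $\sW_\nu(x)\ne0$.
\end{proof}

\begin{Cor}\label{Cor_bound}
For a finite-dimensional $A\in\Rep(\dP)$ one has
$$
\dim\Ext^n(A,\cR_\mu)\le\dim\Hom_{\dP}(A,\cR_\mu\otimes\sS_P^{n/2})<\infty.
$$
\end{Cor}
\begin{proof}
The middle term is $\dim\Hom_{\dT}(A,e^\mu\otimes\sS_P^{n/2})$, which is additive in $A$. The left term is subadditive. So we may take $A=J(L)$ and use (\ref{ext_colimit}). For $\lambda$ deep, Kempf's vanishing theorem gives a filtration of $U_!^\lambda\otimes L$ by the modules $U_!^{\lambda+\eta}$, where $\eta$ runs through the weights of $L$ with multiplicities. By Lemma~\ref{Lm_finite}~i), the terms of the colimit eventually have dimension at most $\sum_\eta\dim(\sS_P^{n/2})_{\eta-\mu}$. This is the required bound.
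\end{proof}

\ssec{A class of degree two}

\begin{Pp}\label{Pp_xi}
Assume that the center of $G$ is connected. Then there is a class $\xi\in\Ext^2_{\Sph_G}(\dg,e)$ with $\wt(\xi)=\pr:\dg\to\dt=H_T^2$.
\end{Pp}
\begin{proof}
Here $P=G$.

\Step1 Let $e=\mathbb Q_\ell$. Take a faithful representation of $G$, and let $\chi$ run through its weights. The associated determinant line bundle on $\Gr_G$ is $G(\cO)$-equivariant. Up to a global sign, $T$ acts on its fibre at $t^\mu$ by $b(\mu)=\sum_\chi\langle\mu,\chi\rangle\chi$. The map $b:\dt^*\to\dt$ is a $W$-equivariant isomorphism. For each $V$, the first Chern class gives an element of $\Ext^2(V,V)$, and this element acts on $\sW_\mu(V)$ by $b(\mu)$.

Take $V$ faithful, and restrict this element of $\Ext^2(V\otimes V^*,e)$ along $\dg\to V\otimes V^*$. We get a class $\xi_0$. By (\ref{fusion}), $\wt(\xi_0)=b\circ b_V\circ\pr$, where $b_V:\dt\to\dt^*$ is the trace form of $V$. The $W$-equivariant automorphism $b\circ b_V$ of $\dt$ preserves the center and is scalar on each simple factor. So it extends to an automorphism of the $\dG$-module $\dg$. Composing $\xi_0$ with the inverse of that automorphism gives $\xi$.

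\Step2 Let $e=\mathbb F_\ell$. We show that $\wt$ is injective on $\Ext^2(\dg,e)$. By (\ref{colimit}), (\ref{fusion}) and Lemma~\ref{Lm_finite}~ii), it is injective on $\Ext^2(e,\cR_\mu)$ for every $\mu$. Since $\cR_0\otimes\dg^*$ is a sum of modules $\cR_\mu$, it is injective on $\Ext^2(\dg,\cR_0)$.

The kernel of $\Ext^2(\dg,e)\to\Ext^2(\dg,\cR_0)$ is a quotient of
$$
\Ext^1(\dg,\cR_0/e)=\Ext^1_{\dG}(\dg,\cR_0/e)=\Ext^2_{\dG}(\dg,e).
$$
The Lie algebra of a simply-connected simple group is the Weyl module of the highest root. So $\dg$ has a Weyl filtration, and the last group vanishes (\cite{Ja}, II.4.13).

\Step3 The Satake equivalence and the weight functors exist over $\ZZ_\ell$ and commute with extension of scalars \cite{MV}. Consider the map of finitely generated $\ZZ_\ell$-modules
$$
\wt:\mathsf X=\Ext^2(\dg_{\ZZ_\ell},\ZZ_\ell)\to\mathsf Y=\Hom_{\dT}(\dg_{\ZZ_\ell},H^2(BT,\ZZ_\ell)).
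$$
The module $\mathsf Y$ is free, and $\mathsf X/\ell$ embeds in the Ext group over $\mathbb F_\ell$. So $\mathsf X/\ell\to\mathsf Y/\ell$ is injective by Step~2. It follows that $\mathsf Y/\wt(\mathsf X)$ has no torsion. By Step~1 a nonzero multiple of $\pr$ lies in $\wt(\mathsf X)$, hence so does $\pr$. Now extend scalars to $e$.
\end{proof}

\ssec{Proof of Theorem~\ref{Th_main}}\label{Sect_proof}

\sssec{} Assume first that the center of $G$ is connected.

\Step1 \emph{The map $\epsilon$ is injective.} We may extend scalars to the algebraic closure of $e$. Take $x\in\dt^*$ which is nonzero on every coroot of $\dG$; this is possible because those coroots are nonzero in $\dt$. The action map $\dP\times\dt^*\to(\dg/\du(P))^*$ has surjective differential at $(1,x)$, so it is dominant. Hence the $\dP$-translates of the kernel of $\sS_P^n\to\Sym^n\dt$ have zero intersection. This gives the claim.

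\Step2 \emph{The image of $\wt$ contains that of $\epsilon$.} The tensor product of an injective module with any module is injective. So a map $f:A\to\cR\otimes\sS_P^n$ lifts to a map $\tilde f:A\to\cR\otimes\dg^{\otimes n}$. Consider
$$
(\id_{\cR}*\xi*\cdots*\xi)\circ\tilde f\in\Ext^{2n}(A,\cR).
$$
By (\ref{fusion}) and Proposition~\ref{Pp_xi}, its image under $\wt$ is $\epsilon(f)$.

\Step3 Let $\dim A<\infty$ and $\cR=\cR_\mu$. By Corollary~\ref{Cor_bound} and Steps 1 and 2, the odd groups vanish, and $\wt$ is injective with the same image as $\epsilon$. Any injective module is a summand of a sum of modules $\cR_\mu$. So the same holds for every injective $\cR$, by Proposition~\ref{Pp_A}~ii).

Write an arbitrary $A$ as the union of its finite-dimensional submodules $A_i$. For $q>0$ one has
$$
R^q\lim_i\Hom_{\dP}(A_i,\cR\otimes\sS^n_P)=\Ext^q_{\dP}(A,\cR\otimes\sS_P^n)=0.
$$
So $\Ext^*(A,\cR)=\lim_i\Ext^*(A_i,\cR)$, and the statement holds for $A$. The isomorphism of the theorem is $\epsilon^{-1}\circ\wt$. It is functorial and respects products, because $\wt$ and $\epsilon$ do.

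\sssec{}\label{Sect_reduction} For a general $G$ put $G'=(G\times T)/Z(G)$. Its center is connected, and $G'/G$ is a torus $S$. Let $P'$, $M'$ be the corresponding subgroups of $G'$. Then $\dP=\dP'/\check S$. Up to a universal homeomorphism, $\Gr_G$ is a union of components of $\Gr_{G'}$. These components correspond to the direct summand $\Rep(\dP)$ of $\Rep(\dP')$.

The functor which forgets $M'(\cO)$-equivariance down to $M(\cO)$-equivariance commutes with $J$, $\CT$, $a$ and $\sW$. So it induces the identity of $\Rep(\dP)$. It is the pullback along an $S$-torsor. Choose an isomorphism $S\iso\mathbb G_m^s$ and pull back along one factor at a time. At each stage, a Gysin sequence relates the Ext groups through multiplication by a class in $H^2(BS,e)=\on{Lie}\check S$.

The map $\wt$ for $G'$ is injective and $H^*(BS,e)$-linear. So these classes act on $\Hom_{\dP'}(A,\cR\otimes\sS_{P'})$ as multiplication by a basis of $\on{Lie}\check S\subset\dg'$. This basis is a regular sequence of invariants in $\sS_{P'}$, with quotient $\sS_P$. The functor $\Hom_{\dP'}(A,\cR\otimes-)$ is exact. Hence all the Gysin sequences are short exact, and $\Ext^*_{\SI_P}(A,\cR)$ is the quotient $\Hom_{\dP}(A,\cR\otimes\sS_P)$ of $\Ext^*_{\SI_{P'}}(A,\cR)$. The compatibilities pass to this quotient. \qed

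\ssec{The $!$-restrictions of $\IC^{\si}_{P,\eta}$}

\begin{Cor}\label{Cor_costalks}
For $\eta\in\Lambda^+_M$ and any $e$, the odd perverse cohomology sheaves of $\CT^!(\IC^{\si}_{P,\eta})$ vanish, and
$$
{}^pH^{2n}\CT^!(\IC^{\si}_{P,\eta})\iso\Sat_M(U_*^\eta\otimes\Sym^n\du(P^-)).
$$
\end{Cor}
\begin{proof}
Let $N$ be an injective $\dM$-module. Then $\cR=\coind_{\dM}^{\dP}N$ is injective. For $A\in\Rep(\dM)$, Theorem~\ref{Th_main} gives
$$
\Ext^*_{\Sph_M}(A,\CT^!\cR)=\Hom_{\dM}(A,N\otimes\sS_P).
$$
As an $\dM$-algebra, $\sS_P=\Sym\du(P^-)\otimes\Sym\dm$. Put $N_n=N\otimes\Sym^n\du(P^-)$, which is again injective. The inclusions $N_n\to N\otimes\sS^n_P$ define a map
$$
\varphi:\oplus_n\Sat_M(N_n)[-2n]\to\CT^!\cR,
$$
functorial in $N$.

Apply $\Ext^*_{\Sph_M}(A,-)$ with $\dim A<\infty$. By Theorem~\ref{Th_main} for the pair $(M,M)$, the source of $\varphi$ gives $\Hom_{\dM}(A,\oplus_nN_n\otimes\Sym\dm)$. The map induced by $\varphi$ is the multiplication. Indeed, if the center of $G$ is connected, this can be checked after applying the injective map $\wt$. In general all the classes involved come from $G'$, by Section~\ref{Sect_reduction}. So $\varphi$ is an isomorphism.

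Now take an injective resolution $N^\bullet$ of $U_*^\eta$. By Corollary~\ref{Cor_IC}, the complex $\coind_{\dM}^{\dP}N^\bullet$ resolves $\IC^{\si}_{P,\eta}$. In the resulting spectral sequence for ${}^pH^*\CT^!$, the odd rows vanish, and the row $2n$ is $N^\bullet\otimes\Sym^n\du(P^-)$. The claim follows.
\end{proof}

\section{Relation with the spectral side}

\ssec{Characteristic zero}

\sssec{} In this subsection $e$ is algebraically closed of characteristic zero, and $G$ is as in (\cite{DL}, Section~4.5). The equivalence $\Xi$ of (\ref{spectral}) is the composition appearing in the main theorem of \emph{loc.\ cit.}, followed by the shift $[-\dim U(P)]$. Thus it is made of the inverse of the Raskin equivalence, the long intertwining functor, and the equivalence of \cite{CD}. Let $i:B\dP\to(\du(P)\times_{\dg}0)/\dP$ be the natural map. The proof given there shows that
\begin{equation}\label{Xi}
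\Xi(\Delta^{-\lambda}*V)\iso i_*(e^{-\lambda}\otimes V)\qquad\text{for }\lambda\in\Lambda^+_{M,ab},\ V\in\Rep(\dG).
\end{equation}

By definition, $\SI_P^{ren}$ is the ind-completion of the image under $\Av_!$ of the constructible $I_P$-equivariant complexes. This image is $\SI_P^c$. Indeed, it is contained in $\SI_P^c$. It contains $\Delta^\nu$ for $\nu\in\Lambda^+$, by the proof of Lemma~\ref{Lm_Raskin}, and it is stable under $\Lambda_{M,ab}$ by (\cite{DL}, 3.1.10). We give $\SI_P^{ren}$ the ind-extension of the t-structure of Proposition~\ref{Pp_A}.

\begin{Thm}\label{Th_texact}
The equivalence $\Xi$ is t-exact.
\end{Thm}
\begin{proof}
It suffices to treat the compact objects. On them both t-structures are bounded. Both hearts consist of the finite-dimensional $\dP$-modules: by Theorem~\ref{Th_heart} on one side, and because $B\dP$ is the underlying classical stack on the other.

By Serre's theorem on $\dG/\dP$, any finite-dimensional $\dP$-module embeds into some $e^{-\lambda}\otimes V$ with $\lambda\in\Lambda^+_{M,ab}$. Apply this to the top cohomology of a compact object $\cF$. We find that, on either side, $\cF$ is connective if and only if $\Hom(\cF,e^{-\lambda}\otimes V[n])=0$ for all such $\lambda$, $V$ and all $n<0$. Now use (\ref{Xi}).
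\end{proof}

\begin{Rem}
The composition written in (\cite{DL}, 1.3.3) omits the long intertwining functor, and without it t-exactness fails. Take $G=PGL_2$, $P=B$ and $\lambda$ minuscule. Under the Raskin equivalence, $\Delta^\lambda$ corresponds to $j_!e[1]$, where $j:\bA^1\to\mathbb P^1=\Gr_G^\lambda$. By (\cite{DL}, Proposition~2.3.9), the map $e_{\mathbb P^1}[1]\to j_*e[1]$ corresponds to $V_*^\lambda\to e^\lambda$. So the skyscraper at infinity corresponds to $e^{-\lambda}[1]$. Hence $j_!e[1]$ corresponds to an object with cohomology in both degrees $-1$ and $0$.
\end{Rem}

\ssec{A counterexample in characteristic two}

\sssec{} Over any field $e$, Koszul duality gives
$$
\Ext^m_{\IndCoh}(i_*A,i_*A')=\bigoplus_{j+2n=m}\Ext^j_{\dP}(A,A'\otimes\sS^n_P),
$$
the splitting being induced by the dilations of $\dg$. This is the $E_2$-term of Corollary~\ref{Cor_ss}. So an equivalence (\ref{spectral}) taking $\Delta^0$ to $i_*e$ would force that spectral sequence to degenerate for $A=A'=e$.

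\begin{Thm}\label{Th_Spin}
Let $k=\mathbb C$, $G=P=\Spin(12)$, and let $e$ have characteristic $2$. Then
$$
\dim H^{32}(BG,e)<\sum_{j+2n=32}\dim H^j(\dG,\Sym^n\dg).
$$
Hence there is no equivalence (\ref{spectral}) taking $\Delta^0$ to $i_*e$.
\end{Thm}
\begin{proof}
Consider the spectral sequence of Corollary~\ref{Cor_ss} for $A=A'=e$. Its terms are finite-dimensional. So it suffices to show that the edge map $H^{32}(BG,e)\to(\Sym^{16}\dg)^{\dG}$ is not surjective. By Theorem~\ref{Th_main}, the composition of this map with the projection to $\Sym^{16}\dt$ is the restriction to $BT$.

The group $\dG$ is adjoint of type $D_6$. So $\dg^*$ is the Lie algebra of the simply-connected group of that type, with Cartan subalgebra $\dt^*$. The Chevalley restriction theorem holds in every characteristic for simple groups other than the $\on{Sp}_{2n}$ \cite{ChR}. Therefore $(\Sym\dg)^{\dG}\iso(\Sym\dt)^W$. It remains to find a $W$-invariant of degree $16$ which does not come from $BG$.

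Let $\pm x_1,\dots,\pm x_6$ be the weights of the vector representation, and put $y=\frac12\sum x_i$. Then $x_1,\dots,x_5,y$ is a basis of $\dt$, and $x_6=x_1+\dots+x_5$ in $\dt$. The $W$-orbit of $y$ in $\dt$ consists of the $16$ elements $y+\sum_{i\in E}x_i$, where $E\subset\{1,\dots,5\}$ has even cardinality. Their product is $W$-invariant and is monic of degree $16$ in $y$.

By Quillen's theorem \cite{Q}, the algebra $H^*(BG,e)$ is generated by the image of $H^*(BSO(12),e)$ and one class of degree $64$. So the image of $H^{32}(BG,e)$ in $H_T$ lies in $e[x_1,\dots,x_5]$. It does not contain the product above.
\end{proof}

\begin{thebibliography}{FFKM}
\bibitem[ADR1]{ADR1} P. Achar, G. Dhillon, S. Riche, Semiinfinite sheaves on affine flag varieties, arXiv:2503.18412.
\bibitem[ADR2]{ADR2} P. Achar, G. Dhillon, S. Riche, Modular intersection cohomology of Drinfeld's compactifications, arXiv:2505.17953.
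\bibitem[AR]{AR} P. Achar, L. Rider, Parity sheaves on the affine Grassmannian and the Mirkovi\'c--Vilonen conjecture, Acta Math. 215 (2015).
\bibitem[ABG]{ABG} S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, Quantum groups, the loop Grassmannian, and the Springer resolution, J. Amer. Math. Soc. 17 (2004).
\bibitem[BR]{BR} P. Baumann, S. Riche, Notes on the geometric Satake equivalence, arXiv:1703.07288.
\bibitem[BW]{BW} D. Benson, J. Wood, Integral invariants and cohomology of $B\Spin(n)$, Topology 34 (1995).
\bibitem[BF]{BF} R. Bezrukavnikov, M. Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, Mosc. Math. J. 8 (2008).
\bibitem[BFGM]{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory, I. Mirkovi\'c, Intersection cohomology of Drinfeld's compactifications, Selecta Math. 8 (2002).
\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, Deformations of local systems and Eisenstein series, Geom. Funct. Anal. 17 (2008).
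\bibitem[BK]{BK} M. Brion, S. Kumar, Frobenius splitting methods in geometry and representation theory, Birkh\"auser, 2005.
\bibitem[CR]{CR} J. Campbell, S. Raskin, Langlands duality on the Beilinson--Drinfeld Grassmannian, preprint, 2023.
\bibitem[ChR]{ChR} P.-E. Chaput, M. Romagny, On the adjoint quotient of Chevalley groups over arbitrary base schemes, J. Inst. Math. Jussieu 9 (2010).
\bibitem[CD]{CD} H. Chen, G. Dhillon, A Langlands dual realization of coherent sheaves on the nilpotent cone, arXiv:2310.10539.
\bibitem[DL]{DL} G. Dhillon, S. Lysenko, Semi-infinite parabolic IC-sheaf, arXiv:2310.06386.
\bibitem[FFKM]{FFKM} B. Feigin, M. Finkelberg, A. Kuznetsov, I. Mirkovi\'c, Semi-infinite flags II, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).
\bibitem[Fe]{Fe} M. Feshbach, The image of $H^*(BG,\ZZ)$ in $H^*(BT,\ZZ)$ for $G$ a compact Lie group with maximal torus $T$, Topology 20 (1981).
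\bibitem[Ga]{Ga} D. Gaitsgory, The semi-infinite intersection cohomology sheaf, Adv. Math. 327 (2018); numbering as in arXiv version 6.
\bibitem[GR]{GR} V. Ginzburg, S. Riche, Differential operators on $G/U$ and the affine Grassmannian, J. Inst. Math. Jussieu 14 (2015).
\bibitem[Ja]{Ja} J. C. Jantzen, Representations of algebraic groups, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[Ju]{Ju} D. Juteau, Modular representations of reductive groups and geometry of affine Grassmannians, arXiv:0804.2041.
\bibitem[Ka]{Ka} J. Kamnitzer, Mirkovi\'c--Vilonen cycles and polytopes, Ann. of Math. 171 (2010).
\bibitem[MR]{MR} C. Mautner, S. Riche, Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture, J. Eur. Math. Soc. 20 (2018).
\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, Ann. of Math. 166 (2007).
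\bibitem[Q]{Q} D. Quillen, The mod 2 cohomology rings of extra-special 2-groups and the spinor groups, Math. Ann. 194 (1971).
\bibitem[RS]{RS} S. Riche, Q. Situ, Parabolic semiinfinite sheaves on affine flag varieties, arXiv:2611.14378.
\bibitem[To]{To} B. Totaro, Hodge theory of classifying stacks, Duke Math. J. 167 (2018).
\bibitem[YZ]{YZ} Z. Yun, X. Zhu, Integral homology of loop groups via Langlands dual groups, Represent. Theory 15 (2011).
\end{thebibliography}
\end{document}
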